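# Integer programming with the Edmonds–Johnson property

Claude

*Autonomous unpublished manuscript*

**Abstract.** An integer matrix has the *Edmonds–Johnson property* if one round of Chvátal–Gomory cuts gives the integer hull, whatever integer bounds are placed on its rows and on the variables. We prove that integer programming is solvable in polynomial time for all such matrices. Algorithms were known for several classes arising from graphs, while a conjectured characterization of the half-integral case was recently disproved. Our algorithm needs no characterization. We show that only cuts modulo 2, 3 and 5 are ever required. We also show that, for any polytope whose vertices have bounded denominators, a point outside the Chvátal–Gomory closure can be cut off by examining polynomially many corner polyhedra.

## 1 Chvátal rank and integer programming

For a rational polyhedron $P\subseteq\mathbb R^n$, let $P_I=\operatorname{conv}(P\cap\mathbb Z^n)$. If $w\in\mathbb Z^n$ and $w\cdot x\ge\delta$ holds on $P$, then the *Chvátal–Gomory (CG) cut* $w\cdot x\ge\lceil\delta\rceil$ holds on $P_I$. The points satisfying all CG cuts form the *CG closure* $P'$.

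When $P'=P_I$, optimality of an integer point has a short certificate. Chvátal [Ch] asked whether there is also a polynomial algorithm; see [BP, CLL] for later work on this question. Separation over $P'$ is NP-hard in general [Ei], and Del Pia [D1] recently showed that 0/1 programming under the promise $P'=P_I$ is as hard as lattice problems.

**The Edmonds–Johnson property.** In classical examples such as matching, the equality $P'=P_I$ is a property of the constraint matrix alone.

**Definition [GS].** A matrix $A\in\mathbb Z^{m\times n}$ has the *Edmonds–Johnson (EJ) property*, or *strong Chvátal rank at most one*, if $P'=P_I$ for every polytope
$$P=\{x\in\mathbb R^n:\ b\le Ax\le b',\ \ l\le x\le u\}\tag{1.1}$$
with integral $b,b',l,u$.

The matrices of strong Chvátal rank zero are the totally unimodular ones, and linear programming handles all of them at once. To our knowledge, the corresponding statement for rank one has been open. It is our main result.

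**Theorem 1.1.** There is a deterministic polynomial-time algorithm which, given a polytope (1.1) whose matrix has the EJ property and a vector $c\in\mathbb Q^n$, minimizes $c\cdot x$ over $P\cap\mathbb Z^n$ or reports that this set is empty. The separation problem for $P_I$ is also solvable in polynomial time.

The proof answers three questions.

1. Which CG cuts are needed?
2. At which vertex of $P$ should one look for a violated cut?
3. Can one separate over the integer hull of the cone at that vertex?

Call an integer vector *primitive* if its entries have greatest common divisor one. A *mod-$p$ cut* is a CG cut derived with multipliers in $\frac1p\mathbb Z$. The first question has the following answer.

**Theorem 1.2.** Let $A$ have the EJ property and primitive rows. Then every vertex of (1.1) lies in $\frac1{30}\mathbb Z^n$. Moreover, $P_I$ is obtained from $P$ by adding mod-2 cuts, mod-3 cuts, and mod-5 cuts derived from two constraints.

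Section 3 shows that the primes 3 and 5 are needed.

The answer to the second question does not involve the EJ property. For a vertex $y$ of $P$, let $K_y$ be the cone defined by all constraints tight at $y$. We call $(K_y)_I$ a *corner polyhedron*, following Gomory [Go], although $K_y$ need not be simplicial.

**Theorem 1.3.** Fix $q\in\mathbb N$. Let $P$ be a polytope, given by rational inequalities, whose vertices lie in $\frac1q\mathbb Z^n$. Suppose we have a separation oracle for $(K_y)_I$ at every vertex $y$. Then, given a rational point $x\in P$, one can in oracle-polynomial time either separate $x$ from $P_I$ or conclude that $x\in P'$.

The third question is settled in Lemma 2.10.

**A comparison with known classes.** The EJ property has been established for:

- matrices whose columns have $\ell_1$-norm at most two [EJ];
- matrices whose rows have $\ell_1$-norm at most two and that have no odd-$K_4$ minor [GS];
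- integral binet matrices [AKPP];
- two classes obtained from incidence matrices by doubling columns [DZ, DMZ].

The algorithms for these classes work with an underlying graph. All these matrices are *totally half-modular*, meaning that their nonsingular square submatrices have half-integral inverses. Gerards and Schrijver conjectured a characterization of the totally half-modular EJ matrices by two excluded minors (see [DMZ]), and Del Pia [D2] disproved it. Theorem 1.1 covers every totally half-modular EJ matrix, and also the EJ matrices outside that class.

**Separation and decomposition.** We use several known ideas. Caprara and Fischetti [CF] expressed the separation of mod-2 cuts as a problem on binary clutters. Separating only the cuts tight at an integer point is *primal separation* [ERV]. We combine it with cost scaling, as in [SWZ]. Appendix B adapts to the modulus three the use of Seymour's decomposition by Artmann, Weismantel and Zenklusen [AWZ]; see [NSZ1] for the related feasibility problem.

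## 2 Proofs of Theorems 1.1, 1.2 and 1.3

We use the following facts from [GLS, Chapter 6]. For rational polyhedra of polynomial facet complexity, separation and optimization are polynomially equivalent. If such a polyhedron is pointed, either oracle also lets us write a given point as a convex combination of at most $n+1$ vertices plus a nonnegative combination of at most $n$ extreme rays. Matroid terminology follows [Ox].

**Definition 2.1.** A finite family $V=(v_e)_{e\in E}$ in $\mathbb Z^n$ is an *EJ family* if $P'=P_I$ for every polyhedron $P$ defined by inequalities of the form $\pm v_e\cdot x\ge\beta$ with $\beta\in\mathbb Z$.

Adding negatives of vectors does not affect this property. So we may write $P=\{x:v_e\cdot x\ge b_e,\ e\in F\}$, with *slacks* $s_e=v_e\cdot x-b_e$. Unless a matroid is named, independence refers to $\mathbb Q$. Taking basic dual solutions shows that $P'$ is cut out of $P$ by the inequalities
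$$\sum_{e\in B}\lambda_es_e\ \ge\ \operatorname{frac}\Big(-\sum_{e\in B}\lambda_eb_e\Big),\tag{2.1}$$
where $B\subseteq F$ is independent, $\lambda\in[0,1)^B$ and $\sum\lambda_ev_e\in\mathbb Z^n$.

**Proposition 2.2.**

1. If $A$ has the EJ property, then its rows and the unit vectors form an EJ family.
2. EJ families are closed under deleting a vector, dividing a vector by the gcd of its entries, and *restricting along $e$*. The last operation views the other vectors as linear forms on the lattice $\{x\in\mathbb Z^n:v_e\cdot x=0\}$.

*Proof.* 1. Let $\Delta$ bound the denominators of all multipliers in (2.1) for this family. Let $P$ be as in Definition 2.1 and let $x\in P'$. Supply each missing bound with a constraint whose slack at $x$ is at least $\Delta$. Then $x$ satisfies (2.1) for the resulting polytope $Q$, so $x\in Q'=Q_I\subseteq P_I$.

2. The first two operations only shrink the class of polyhedra. For the third, add the equation $v_e\cdot x=0$. Every integral linear form on the sublattice extends to $\mathbb Z^n$, so the two notions of closure agree. ∎

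**Definition 2.3.** For an independent set $B$, put
$$H(B)=\Big\{\lambda\in(\mathbb Q/\mathbb Z)^B:\sum\lambda_ev_e\in\mathbb Z^n\Big\},\qquad L(B)=\{(v_e\cdot x)_{e\in B}:x\in\mathbb Z^n\}.$$
For a prime $p$, a *$p$-word* is a vector $\mu\in\mathbb F_p^E$ with $\sum\mu_ev_e\equiv0\pmod p$. We write $M_p$ for the matroid of $V$ over $\mathbb F_p$. The ranks over $\mathbb F_p$ and $\mathbb Q$ are $\operatorname{rk}_p$ and $\operatorname{rk}_0$.

The group $H(B)$ is the annihilator of the lattice $L(B)$. Its order is the index of the lattice generated by $B$ in $\mathbb Z^n\cap\operatorname{span}B$. Its elements of order $p$ are the nonzero $p$-words on $B$, divided by $p$.

Deleting $e$ from $B$ keeps the elements of $H(B)$ with $\lambda_e=0$. Restricting along $e$ forgets the coordinate $e$. Let $\pi_e$ denote the projection onto that coordinate.

**Proposition 2.4.** Let $B$ be an independent EJ family, $L=L(B)$ and $t\in\mathbb Z^B$. Suppose that $\alpha\cdot s\ge\beta$, with $\beta>0$ and $\alpha\cdot L=\mathbb Z$, defines a facet of $\operatorname{conv}((t+L)\cap\mathbb R^B_+)$. Then $\beta<1$.

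*Proof.* This polyhedron is $P_I$ in slack coordinates, for $b=-t$. So the facet is one of the inequalities (2.1), with $\lambda=\theta\alpha$ and $\theta\beta<1$. Since $\lambda\cdot L\subseteq\mathbb Z$, we have $\theta\ge1$. ∎

Lemma A.1 in the Appendix uses this proposition to list the possible groups on two elements. The general case follows from that list.

**Lemma 2.5.** Let $B$ be an independent EJ family of primitive vectors.

1. Each group $\pi_eH(B)$ has order 1, 2, 3 or 5. In particular, $30H(B)=0$, and words on $B$ for different primes have disjoint supports.
2. For $p\in\{3,5\}$, the circuits of $M_p|B$ are pairwise disjoint. For $p=5$ they have two elements.

*Proof.* By primitivity, no nonzero element of $H(B)$ is supported on a single coordinate.

1. Suppose this fails for $e$. Choose a minimal set $X\subseteq B$ containing $e$ with $|\pi_eH(X)|\notin\{1,2,3,5\}$.

For $f\in X-e$, restrict $X$ along all its elements except $e$ and $f$, and apply Lemma A.1. In the notation of that lemma, $|\pi_eH(X)|=k_eD$ and $k_e=|\pi_eH(X-f)|$. Both $k_e$ and $D$ lie in $\{1,2,3,5\}$, so both exceed one. Hence $D=2$ and $k_f=1$, which gives $|\pi_fH(X)|=2$.

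This holds for every $f\in X-e$. Thus $2H(X)$ is supported on $e$, so it is zero. Then $|\pi_eH(X)|\le2$, a contradiction.

2. Delete all elements outside the supports of the $p$-words. By part 1, the group now consists exactly of the $p$-words divided by $p$. Deletion and restriction act on it as deletion and contraction in $M_p$.

If two distinct circuits meet, there is a minor consisting of three parallel elements. Its lattice is $L=\{s\in\mathbb Z^3:s\bmod p\in\mathbb F_p\rho\}$, where $\rho$ has no zero entry.

For $p=3$, change signs so that $\rho=(1,1,1)$. The points of $(0,1,2)+L$ have three distinct residues, so the nonnegative ones satisfy $\frac13(s_1+s_2+s_3)\ge1$. Equality holds at the three cyclic shifts of $(0,1,2)$. This facet contradicts Proposition 2.4.

For $p=5$, two entries of $\rho$ agree up to sign. Deleting the third gives a pair with $D=5$ and $a=\pm1$, contrary to Lemma A.1. Similarly, the word of a circuit with at least three elements has two nonzero entries that agree up to sign. Restricting along all other elements gives the same contradiction. ∎

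For a $p$-word $\mu$ on $F$ with entries in $\{0,\dots,p-1\}$, call the mod-$p$ cut
$$\mu\cdot s\ge(-\mu\cdot b)\bmod p$$
its *$p$-inequality*.

**Corollary 2.6.** Let $P$ be defined by an EJ family of primitive vectors. Its vertices lie in $\frac1{30}\mathbb Z^n$. Moreover, $P_I$ is cut out of $P$ by the 2-inequalities, the 3-inequalities supported on circuits of $M_3$, and the 5-inequalities supported on two elements.

*Proof.* A vertex is determined by a basis $B$, and $30H(B)=0$ says that the inverse of this basis has entries in $\frac1{30}\mathbb Z$.

By Lemma 2.5, each multiplier in (2.1) is a sum of multipliers of the three listed types, with disjoint supports. The fractional part is subadditive, so their inequalities imply (2.1). ∎

For the next four lemmas, $V$ is an EJ family of primitive vectors that contains the unit vectors. We first treat the prime two.

Recall that the words of the dual Fano matroid $F_7^*$ form a three-dimensional binary space. Its seven coordinates are the seven nonzero linear forms on that space, and every nonzero word has weight four. The obstruction in the next proof is the odd $K_4$ of [GS].

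**Lemma 2.7.** Let $T\subseteq E$ and $f\in E$, with $v_f$ outside the rational span of $T$. Then $M_2|(T\cup\{f\})$ has no $F_7^*$ minor containing $f$.

*Proof.* Suppose $(M_2/Z)|S\cong F_7^*$, where $f\in S$, $S\cup Z\subseteq T\cup\{f\}$, and $Z$ is independent in $M_2$. Restricting along a vector that is nonzero modulo two contracts it in $M_2$. Restrict along $Z$.

Let $\mathcal R$ be the lattice of integer relations on $S$. Then $\mathcal R/2\mathcal R$ embeds in the space of 2-words on $S$. Every relation vanishes at $f$, so $\mathcal R$ has rank at most two.

Extend a basis of $S$ to a basis of $M_2/Z$, and restrict along the added elements one at a time. The 2-words on $S$ do not change, and each step raises the rank of $\mathcal R$ by at most one. At the end the ambient lattice has rank four, since $V$ contains the unit vectors, and so $\mathcal R$ has rank three.

We can therefore stop when $\mathcal R$ has rank two. Keep only $S$, and divide its vectors by their gcds, which are odd. This gives an EJ family of seven primitive vectors with $\operatorname{rk}_0=5$ and $\operatorname{rk}_2=4$.

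Write $\mathcal R=\{(\xi\cdot k_e)_{e\in S}:\xi\in\mathbb Z^2\}$ with $k_e\in\mathbb Z^2$. Modulo two, one vector $k_0$ is zero. The others form three pairs $k_i,k_{i'}$, for $i=1,2,3$, one pair in each nonzero class.

The set $B=S\setminus\{e,e'\}$ is a basis exactly when $\det(k_e,k_{e'})\neq0$. In that case
$$|H(B)|=h\,|\det(k_e,k_{e'})|,$$
where $h$ is the index of the lattice generated by $S$ in $\mathbb Z^n\cap\operatorname{span}S$. The number $h$ is even because $\operatorname{rk}_2<\operatorname{rk}_0$.

Exactly one nonzero 2-word lives on $B$, and it covers four of the five elements. By Lemma 2.5(1) and primitivity, $|H(B)|=2$. Hence every nonzero determinant is $\pm1$.

It follows that $k_0=0$ and $k_{i'}=\pm k_i$. After sign changes, $k_{i'}=k_i$ and $k_1+k_2+k_3=0$. The only relations are therefore
$$v_1+v_{1'}=v_2+v_{2'}=v_3+v_{3'}.$$

Let $P=\{x:v_0\cdot x\ge-1,\ v_e\cdot x\ge0\text{ for }e\ne0\}$. Choose $x^*$ with $v_0\cdot x^*=-1$ and $v_e\cdot x^*=\frac13$ for $e\neq0$. The nontrivial inequalities (2.1) come from 2-words through the element $0$. Each such word contains three other elements, so $x^*\in P'$.

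Now let $x\in P$ be integral with $v_0\cdot x=-1$. By parity, some $v_e\cdot x$ with $e\neq0$ is nonzero. Hence $(v_1+v_{1'})\cdot x\ge1$. At $x^*$ this form equals $\frac23$, so $x^*\notin P_I$, a contradiction. ∎

We will use the following theorem of Truemper [Tr] on the max-flow min-cut matroids of Seymour [Se1].

> Given a binary matroid with no $F_7^*$ minor containing an element $f$, and nonnegative weights on the other elements, a minimum-weight circuit through $f$ can be found in polynomial time.

**Lemma 2.8.** Let $T\subseteq E$ and $y\in\frac12\mathbb Z^n$, with $b_e=v_e\cdot y$ integral for all $e\in T$. One can optimize in polynomial time over the integer hull of $\{x:v_e\cdot x\ge b_e,\ e\in T\}$.

*Proof.* We work in slack coordinates. Let $U$ and $\Gamma$ be the images of $\mathbb R^n$ and $\mathbb Z^n$ under $x\mapsto(v_e\cdot x)_{e\in T}$, and put $U_+=U\cap\mathbb R^T_+$. Since $b\in U$, the cone becomes $U_+$. By an *integer point* we mean a point of $\Gamma-b$.

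For odd $p$, every $p$-word satisfies $\mu\cdot b\in\frac p2\mathbb Z\cap\mathbb Z=p\mathbb Z$, so its inequality is trivial. Call the support $C$ of a 2-word *odd* if $b(C)=\sum_{e\in C}b_e$ is odd. By Corollary 2.6, the integer hull is
$$S=\{s\in U_+: s(C)\ge1\text{ for all odd }C\}.\tag{2.2}$$
If $S\ne\emptyset$, its recession cone is $U_+$. By linear programming duality we either detect unboundedness or replace the objective by some $c\in\mathbb Z^T_+$.

*An initial vertex.* A face of $U_+$ contains an integer point if and only if its linear hull does. This can be tested by linear programming and the Hermite normal form. In particular, we can test whether $S=\emptyset$.

Otherwise, greedily find a maximal $Z\subseteq T$ such that some integer point of $U_+$ vanishes on $Z$. Every such point has $s_e\ge1$ outside $Z$, and no odd set lies inside $Z$. By (2.2), the face $s_Z=0$ of $S$ is
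$$\{s\in U:s_Z=0,\ s_e\ge1\text{ for }e\notin Z\}.$$
Linear programming gives one of its vertices.

*An improving step.* Let $s$ be a vertex of $S$, and put $T_0=\{e:s_e=0\}$. The odd sets tight at $s$ are the supports of the 2-words on $T_0\cup\{f\}$ through $f$, where $f$ ranges over the elements with $s_f=1$. For each such $f$, the vector $v_f$ is outside the span of $T_0$, because $s\in U$.

Lemma 2.7 and Truemper's theorem now give a separation algorithm for the tangent cone of $S$ at $s$. Given $d\in U$, first check that $d\ge0$ on $T_0$. Then, for each $f$, minimize $d(C)$ over the circuits $C$ through $f$ in $M_2|(T_0\cup\{f\})$.

We can thus certify that $s$ is optimal, or find an edge direction $d$ with $c\cdot d<0$. Scale $d$ to be primitive in $\Gamma$. The other end of the edge is $s+kd$, where $k$ is the largest integer with $s+kd\ge0$.

*The number of steps.* Let $R$ be primitive in $\Gamma$ on an extreme ray of $U_+$, and suppose $R_e>0$. There is a basis $B\ni e$ of $T$ such that $R$ vanishes on $B-e$. Since $30\mathbb Z^B\subseteq L(B)$, we have $30R/R_e\in\Gamma$. Thus $R_e\le30$.

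A vertex $s$ of $S$ is a nonnegative combination of at most $|T|$ such rays. Each coefficient is less than one, since otherwise $s\pm R\in S$. Hence $\|s\|_1\le30|T|^2$.

Now optimize successively for $c^j=\lfloor c/2^j\rfloor$, with $j$ decreasing to zero from a value for which $c^j=0$. As $c^j-2c^{j+1}$ is a 0/1 vector, an optimal vertex $s$ for $c^{j+1}$ is within $\|s\|_1$ of optimal for $c^j$. Each phase therefore takes at most $30|T|^2$ steps. ∎

We turn to the prime three. A subspace is *regular* if it is the kernel, or equivalently the row space, of some totally unimodular matrix.

**Lemma 2.9.** Suppose that $M_3|N$ is connected and $\operatorname{rk}_3N<\operatorname{rk}_0N$. Then $\operatorname{rk}_0N-\operatorname{rk}_3N=1$, and the space $U_N=\{(v_e\cdot x)_{e\in N}:x\in\mathbb R^n\}$ is regular.

*Proof.* Let $\Lambda$ be the lattice generated by $N$, and put $W=\Lambda/3\Lambda$. Vectors independent in $W$ are independent over $\mathbb Q$.

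For a 3-word $\mu$ on $N$, let $[\mu]\in W$ be the class of $\sum\mu_ev_e$. These classes form the kernel $W_0$ of the map $W\to\mathbb F_3^n$. It has dimension $\operatorname{rk}_0N-\operatorname{rk}_3N\ge1$, and $M_3|N$ is represented in $W/W_0$.

We use the standard fact that, in a connected represented matroid, the words of the circuits through a fixed element $e$ span all words. Indeed, given a circuit $C_0$ avoiding $e$, take a circuit $C_1\ni e$ meeting $C_0$, with $C_0\cup C_1$ minimal. This union has nullity two and contains a second circuit through $e$.

**Claim.** If $C\subseteq N$ is a circuit of $M_p$ that is independent over $\mathbb Q$, with word $\mu$, then $p=3$ and $[\mu]$ spans $W_0$.

*Proof of the claim.* Put $z_C=[\mu]$ if $p=3$, and $z_C=0$ otherwise. Suppose $z_C$ does not span $W_0$. Fix $e\in C$. There is a circuit $C'\ni e$ of $M_3|N$ whose word has a class $z$ that is not a multiple of $z_C$.

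Choose a minimal $J\subseteq C'\setminus C$ such that $J\cup C$ spans $z$ in $W$. Then:

- $J$ is independent in $W$ modulo the span of $C$;
- there is a 3-word $\nu$ on $J\cup C$ with $[\nu]=z$ that is nonzero on every element of $J$;
- no nonzero 3-word lives on $J$, because $J\subsetneq C'$.

Suppose first that $J\cup C$ is independent over $\mathbb Q$. By Lemma 2.5, the restriction of $\nu$ to $C$ is zero if $p\ne3$, and a multiple of $\mu$ if $p=3$. Its restriction to $J$ is then a word, so it vanishes. Thus $z$ is a multiple of $z_C$, a contradiction.

So $J\cup C$ is dependent over $\mathbb Q$, and therefore $C$ is dependent in $W$. By Lemma 2.5(1), this forces $p=3$. The relations on $J\cup C$ in $W$ are then the multiples of $\mu$. Hence $J\cup C$ has a primitive integer relation $g$, unique up to sign, and $g\equiv\pm\mu\pmod3$.

Since $C$ is independent over $\mathbb Q$, we have $g_j\ne0$ for some $j\in J$, and $3\mid g_j$. The set $B=(J\cup C)-j$ is independent. Express the integer vector $\frac13\sum\nu_iv_i$ in terms of $B$. Its coefficient at $e$ is
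$$\tfrac13\big(\nu_e-\nu_jg_e/g_j\big).$$
Neither $\nu_j$ nor $g_e$ is divisible by three, so the denominator is divisible by nine. This contradicts Lemma 2.5(1) and proves the claim.

Every basis $B$ of $N$ is dependent modulo three. By the claim, $W_0$ is spanned by a single vector $z$, which gives the first assertion.

The claim also shows that $H(B)$ is a 3-group. So the lattice generated by $B$ has index a power of three in $\Lambda$. It remains to show that this index is always one. Let $\widetilde M$ be the matroid of $N$ in $W$.

*Suppose $\widetilde M$ is disconnected.* No single component spans $z$, since that component would be a separator of $M_3|N$. So no circuit of $\widetilde M$ spans $z$. Every circuit of $\widetilde M$ is therefore a circuit of $M_3$ whose word has class zero. By the claim, it is dependent over $\mathbb Q$. Hence every basis of $N$ is independent in $W$ and has index one.

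*Suppose $\widetilde M$ is connected.* A basis of $\widetilde M$ generates $\Lambda$. Let $R$ be the matrix of coordinates of the other vectors in this basis. Every nonzero subdeterminant of $R$ is a power of three up to sign, and so is odd. The entries $\pm1$ form a connected bipartite graph on the rows and columns.

If there is another nonzero entry, choose one whose row and column are closest in this graph. Together with a shortest path, it forms a chordless cycle in the support of $R$. The corresponding subdeterminant is $\pm1\pm3^k$ with $k\ge1$, which is even and nonzero. This is impossible.

Thus $R$ is a $\{0,\pm1\}$ matrix with no subdeterminant $\pm2$. Such a matrix is totally unimodular [Sch, Theorem 19.3]. ∎

**Lemma 2.10.** Let $y$ be a vertex of a polyhedron defined by $V$. One can separate over $(K_y)_I$ in polynomial time.

*Proof.* Let $T$ be the set of constraints tight at $y$. Given $x\in K_y$, we check its slack vector against the three families of Corollary 2.6. The 5-inequalities on two elements can be enumerated.

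The point $15y$ is half-integral, and $15b\equiv b\pmod2$. So the 2-inequalities on $T$ define the polyhedron (2.2) of the cone with apex $15y$. Lemma 2.8 lets us separate over it.

Each relevant 3-inequality is supported on one component $N$ of $M_3|T$. A word with $[\mu]=0$ is the reduction of an integer relation $g$ on $N$, and such a relation satisfies $g\cdot b=0$. So if $\operatorname{rk}_3N=\operatorname{rk}_0N$, all 3-inequalities on $N$ are trivial.

Otherwise Lemma 2.9 applies. Choose a word $\gamma$ on $N$ with $[\gamma]\ne0$, and put
$$Q_N=\operatorname{conv}\{s\in U_N\cap\mathbb Z^N_+:\ \gamma\cdot s\equiv-\gamma\cdot b\pmod3\}.$$
This polyhedron contains the slacks on $N$ of every integer point of $K_y$. Every word on $N$ is a multiple of $\gamma$ plus the reduction of an integer relation. Hence $Q_N$ satisfies all 3-inequalities on $N$.

As $U_N$ is regular, Lemma B.1 optimizes over $Q_N$, so we can also separate over it. If $x$ passes all these tests, Corollary 2.6 gives $x\in(K_y)_I$. ∎

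We can now prove the three theorems.

*Proof of Theorem 1.2.* This follows from Proposition 2.2 and Corollary 2.6. ∎

*Proof of Theorem 1.3.* Write $x$ as a convex combination of at most $n+1$ vertices of $P$, and let $Y_0$ be the set of these vertices. For $j=0,\dots,q-1$, build $Y_{j+1}$ by processing each $y\in Y_j$ as follows.

1. Test whether $x\in(K_y)_I$. If not, return the separating inequality, which is valid for $P_I$.
2. Otherwise decompose $x$ into vertices $z$ and extreme rays $R$ of $(K_y)_I$.
3. Each resulting direction $d=z-y$ or $d=R$ lies in $K_y-y$. Use a ratio test to find $\varepsilon>0$ with $y+\varepsilon d\in P$. Decompose this point into at most $n+1$ vertices of $P$, and add them to $Y_{j+1}$.

Each round multiplies the number of vertices by $O(n^2)$, so the procedure is polynomial for fixed $q$. We claim that $x\in P'$ if no inequality is returned.

Suppose instead that $w\cdot x<\beta$, where $w\in\mathbb Z^n$ and $\beta=\lceil\min_{u\in P}w\cdot u\rceil$. Some $y\in Y_0$ has $w\cdot y<\beta$.

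Consider any $y\in Y_j$ with $j<q$ and $w\cdot y<\beta$. In step 2, either some ray has $w\cdot R<0$, or some vertex has $w\cdot z<\beta$. In the latter case $z$ is integral, so
$$w\cdot z\le\beta-1<w\cdot y.$$
In both cases step 3 uses a direction along which $w$ decreases. Therefore some $y'\in Y_{j+1}$ has $w\cdot y'<w\cdot y$, and hence $w\cdot y'\le w\cdot y-\frac1q$.

After $q$ rounds we reach a vertex of $P$ with value below $\beta-1$. This contradicts the definition of $\beta$. ∎

*Proof of Theorem 1.1.* Remove zero rows, after checking their bounds. Divide each other row by its gcd and round its bounds inward. This preserves the integer points and, by Proposition 2.2, the EJ property.

By Theorem 1.2 and Lemma 2.10, we can apply Theorem 1.3 with $q=30$. Since $P'=P_I$, it gives an exact separation algorithm for $P_I$. The ellipsoid method then finds an optimal vertex of $P_I$ or shows that $P_I=\emptyset$. ∎

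## 3 Example showing that the primes 3 and 5 are needed

**Example 3.1.** Consider the matrices $\begin{pmatrix}1&3\end{pmatrix}$ and $\begin{pmatrix}2&1\\-1&2\end{pmatrix}$. Neither is totally half-modular.

**Claim.** Both have the EJ property. The first requires mod-3 cuts and the second requires mod-5 cuts.

*Proof.* Polytopes of dimension at most one satisfy $P'=P_I$. The integer hull of a rational polygon is the intersection of the integer hulls of the cones and strips formed by pairs of its facets. This is due to Bell and Fisher [BF]; see [BJ, Appendix B] for another proof.

Our rows are primitive, so the strips are integral. For a cone of determinant $D>1$, the integer points are the slack vectors $s\in\mathbb Z^2_+$ with $s_1+as_2\equiv r\pmod D$. Up to exchanging coordinates, the cases with $r\ne0$ are as follows.

| $(D,a)$ | $r$ | Facets other than $s\ge0$ |
|---|---|---|
| $(2,1)$, $(3,1)$ | any | $s_1+s_2\ge r$ |
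| $(3,2)$ | $1$ | $2s_1+s_2\ge2$ |
| $(3,2)$ | $2$ | $s_1+2s_2\ge2$ |
| $(5,2)$ | $1$ | $3s_1+s_2\ge3$ |
| $(5,2)$ | $2,4$ | $s_1+2s_2\ge r$ |
| $(5,2)$ | $3$ | $s_1+2s_2\ge3$ and $3s_1+s_2\ge4$ |

Each of these is a $D$-inequality, so both matrices have the EJ property.

The first matrix has a cone with $D=3$ and the second has one with $D=5$. Take $r\ne0$ and place all other bounds far away. The apex is then fractional, and it satisfies every $p$-inequality with $p\in\{2,3,5\}\setminus\{D\}$. ∎

## 4 Future directions

Our running time has a large exponent, because Theorem 1.3 is applied with $q=30$ and the ellipsoid method is nested. A combinatorial algorithm would be of interest. Our algorithm also assumes the EJ property, and we have not addressed the complexity of recognizing it.

One can also allow more rounds of cuts. The *strong Chvátal rank* of $A$ is the largest number of rounds needed by a polytope (1.1).

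**Conjecture 1.** For every fixed $k$, integer programming is solvable in polynomial time for matrices of strong Chvátal rank at most $k$.

Theorem 1.1 is the case $k=1$. For larger $k$, one would need both an extension of Theorem 1.3 to higher closures and a replacement for Lemma 2.5.

## A Corners defined by two constraints

Every lattice $L\subseteq\mathbb Z^2$ of full rank can be written as
$$L=\{(k_1t_1,k_2t_2):t\in L_0\},\qquad L_0=\{t\in\mathbb Z^2:t_1\equiv at_2\ (\mathrm{mod}\ D)\},$$
where $k_1,k_2,D\ge1$ and $\gcd(a,D)=1$. In the annihilator of $L$, the subgroup supported on coordinate $i$ has order $k_i$. The projection onto that coordinate has order $k_iD$.

**Lemma A.1.** If $L=L(B)$ for an independent EJ family $B$ of two vectors, then one of the following holds.

1. $D=1$.
2. $D=2$ and $\min(k_1,k_2)=1$.
3. $D=3$ and $k_1=k_2=1$.
4. $D=5$, $a\equiv\pm2$ and $k_1=k_2=1$.

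*Proof.* Negating a vector replaces $a$ by $-a$. Exchanging the two vectors replaces $a$ by $a^{-1}$.

Let $\alpha\cdot t\ge\beta$ be a facet of the convex hull of the nonnegative points in a coset of $L_0$, with $\beta>0$, $\alpha\ge0$ and $\alpha\cdot L_0=\mathbb Z$. The substitution $s_i=k_it_i+k_i-1$ maps these points onto the nonnegative points in a coset of $L$. Proposition 2.4 gives
$$\beta+\alpha_1\Big(1-\frac1{k_1}\Big)+\alpha_2\Big(1-\frac1{k_2}\Big)<1.\tag{A.1}$$

For $D=2$, the facet $\frac12(t_1+t_2)\ge\frac12$ gives case 2.

Let $D\ge3$. Choose signs so that $1\le a<D/2$, and put $r=D-2a$. We show that $r=1$. Suppose $r\ge2$, let $m=\max(r,\lceil D/2\rceil)<D$, and consider the coset $t_1-at_2\equiv m$. Its nonnegative points satisfy
$$2t_1+rt_2\ge2m,\tag{A.2}$$
for the following reasons.

- If $m=r$, then $t_2=0$ gives $t_1\ge r$, and $t_2=1$ gives $t_1\ge D-a>r$. The case $t_2\ge2$ is immediate.
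- If $m=\lceil D/2\rceil$, the left side is congruent to $2m$ modulo $D$, so a smaller value would be 0 or 1. The origin is not in the coset, and the value 1 is impossible because $r\ge2$.

Equality holds in (A.2) at $(m,0)$ and $(m-r,2)$, so it defines a facet. The vector $\alpha=(2,r)/D$ takes the values 2 and 1 on the generators $(D,0)$ and $(a,1)$ of $L_0$. Since $\beta=2m/D\ge1$, this contradicts (A.1).

Thus $2a\equiv\pm1\pmod D$. By symmetry $2a^{-1}\equiv\pm1$, and so $4\equiv\pm1\pmod D$. Hence $D\in\{3,5\}$ and $a\equiv\pm2$.

Choose signs so that $L_0$ is given by $t_1+2t_2\equiv0$. The coset $t_1+2t_2\equiv D-1$ has the facet $t_1+2t_2\ge D-1$, through $(D-1,0)$ and $(D-3,1)$. With $\alpha=(1,2)/D$, inequality (A.1) forces $2(1-1/k_2)<1$. So $k_2=1$, and by symmetry $k_1=1$. ∎

## B Regular cones with a congruence modulo three

A *circuit* of a regular space is a nonzero vector of minimal support, scaled to have entries in $\{0,\pm1\}$. The supports of the circuits define a regular matroid. Every nonnegative integer vector of the space is a sum of nonnegative circuits. We use two results.

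**Decomposition** ([Se2, DK]; see [FGLS, Section 3] for this form). Given a regular matroid, one can compute in polynomial time a tree of matroids with the following properties.

- Each node is graphic, cographic, or obtained from $R_{10}$ by deletions and parallel extensions.
- Nonadjacent nodes are disjoint. Adjacent nodes share nothing, one element, or a common triangle.
- The given matroid is obtained by performing the corresponding 1-, 2- and 3-sums, in any order.

Each circuit of such a sum either lies in one part, or is the symmetric difference of two circuits, one from each part, that meet the shared set in the same single element.

**Congruency constraints** [NSZ2]. For a fixed prime power $m$, one can minimize a submodular function in polynomial time over the sets $X$ of a lattice family that satisfy $|X|\equiv r\pmod m$.

**Lemma B.1.** Given a regular space $U\subseteq\mathbb R^N$, $c\in\mathbb Q^N$, $\gamma\in\mathbb F_3^N$ and $r\in\mathbb F_3$, one can minimize $c\cdot s$ over $\{s\in U\cap\mathbb Z_+^N:\gamma\cdot s=r\}$ in polynomial time.

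*Proof.* If $c$ is negative somewhere on $U\cap\mathbb R^N_+$, the problem is unbounded or infeasible, and solving it for $c=0$ tells us which. Otherwise, linear programming duality lets us assume $c\ge0$. We may also assume $r\ne0$.

Call $\gamma\cdot s$ the *residue* of $s$. For each $g\ne0$, we will find a nonnegative integer vector $s^g\in U$ of residue $g$ that costs no more than any nonnegative circuit of residue $g$, provided such a circuit exists.

This suffices. A circuit decomposition of a feasible vector contains a circuit of residue $r$ or two circuits of residue $-r$. So the cheaper of $s^r$ and $2s^{-r}$ is optimal, and the problem is infeasible if neither is found.

Compute the decomposition tree. Represent each node by a regular space, choosing signs so that each shared triangle is the same signed circuit in both nodes. The sum of spaces $U'$ and $U''$ along a shared set $Z$ is
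$$\{(s',s''):\ (s',t)\in U'\text{ and }(s'',-t)\in U''\text{ for some }t\in\mathbb R^Z\}.$$
It is regular and represents the matroid sum; see [Br] and [Sch, Section 19.4]. A regular space is determined by its matroid up to the signs of the coordinates. After changing signs, we may therefore assume that the sum of all nodes is $U$.

Take a leaf $U'$ with shared set $Z$. Let $t$ be zero or a signed unit vector in $\mathbb R^Z$, and let $g\in\mathbb F_3$. We look for an integer vector $(s',t)\in U'$ with $s'\ge0$ and residue $g$, costing no more than any circuit of this form. If no such circuit exists, the search may fail. There are three cases.

- *Graphic leaf.* The space consists of the circulations of a digraph. Delete the arcs of $Z$. Find a shortest walk of residue $g$ that is closed if $t=0$, and that otherwise joins the ends of the arc selected by $t$ in the required direction. This is a shortest path problem on pairs consisting of a vertex and a residue.
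- *Cographic leaf.* Each circuit has the form $uv\mapsto\chi_X(v)-\chi_X(u)$ for a vertex set $X$. The condition $s'\ge0$ and the prescribed value $t$ require only implications $u\in X\Rightarrow v\in X$ and fixed memberships. They therefore define a lattice family. Cost and residue are additive in $X$. Replace each vertex by three, four or five copies tied together, so that the residue becomes $|X|\bmod3$, and apply [NSZ2].
- *Leaf derived from $R_{10}$.* Circuits have at most six elements, so we enumerate them.

Record the vectors found for $t=0$ as candidates, and remove the leaf. In its neighbor, replace $Z$ by one new element for each vector $(s',t)$ found with $t\neq0$. This element is a parallel copy of the element selected by $t$, signed so that one unit on it stands for $-t$. Give it the cost and residue of $s'$. The neighbor remains in its class.

Every nonnegative integer vector of the new instance expands to one of the old instance with the same cost and residue. Conversely, consider a nonnegative circuit of the old instance.

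- If it lies in the leaf, a recorded candidate has the same residue and no larger cost.
- If it avoids the leaf, it survives unchanged.
- Otherwise it splits into circuits $(s',t)$ and $(s'',-t)$, with $t$ a signed unit vector. Replacing $s'$ by the appropriate new element gives a nonnegative circuit with the same residue and no larger cost.

Repeat until one node remains, and treat that node with $Z=\emptyset$. The cheapest candidate of residue $g$, expanded to the original instance, is the required $s^g$.

Each step adds at most 18 elements and multiplies the sizes of the stored numbers by at most a polynomial factor. All encoding lengths, and hence the running time, remain polynomial. ∎
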